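\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calV}{\mathcal V}
\newcommand{\calJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\rin}{r_{\rm in}}
\newcommand{\rout}{r_{\rm out}}
\newcommand{\til}{\tilde}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Rough potentials on adiabatic backgrounds]{Absolutely Continuous Spectrum for Coulomb and Slower Potentials on Adiabatic Backgrounds}
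\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\it Mathematics Subject Classification}. Primary: 35J10; Secondary: 35P25, 81Q10}
\thanks{{\it Key words}. Schr\"odinger operator, absolutely continuous spectrum, Coulomb perturbations, $L^2$ conjecture}

\begin{abstract}
Let $V$ be an arbitrary real potential on $\R^d$, $d\ge2$, with
\[
|V(x)|\le C(1+|x|)^{-\gamma}\qquad\qquad \tfrac12<\gamma\le1
\]
and let $0<\alpha<2\gamma-1$. We prove that for almost every $W$ from an explicit family of smooth, radial, slowly varying potentials of size $O(|x|^{-\alpha})$, the operator $-\Delta+V+W$ has absolutely continuous spectrum of infinite multiplicity at almost every positive energy. No regularity, oscillation or randomness of $V$ is assumed. The exponent $\frac12$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

The subject of this paper is the absolutely continuous (a.c.) spectrum of Schr\"odinger operators on $L^2(\R^d)$ whose potentials are real and measurable, and obey
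\begin{equation}\label{1.1}
|V(x)|\le C(1+|x|)^{-\gamma}
\end{equation}
For $\gamma>1$ the a.c.\ part of $-\Delta+V$ is unitarily equivalent to $-\Delta$ \cite{Ag}. We are interested in the Coulomb case $\gamma=1$ and in slower decay.

In one dimension this range is well understood. The a.c.\ spectrum fills $[0,\infty)$ when $\gamma>\frac12$ \cite{CK,Rem}, and more generally when $V\in L^2$ \cite{DK}. It can be empty when $\gamma=\frac12$ \cite{KLS}. The sharpest results come from sum rules, which bound a Szeg\H o-type integral of the logarithm of the spectral density \cite{DK,KS,SZ}. In this way Zlato\v s \cite{Zla} completed the solution of Askey's problem on Jacobi matrices with $a_n=1+A/n$ and $b_n=B/n$ up to $O(n^{-1-\eps})$ errors: the Szeg\H o condition holds exactly when $2A\ge|B|$. There the potential has a smooth long-range part and a rough part, and the rough part is short-range.

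Much effort has gone into carrying this theory over to $d\ge2$ (see the surveys \cite{DeK,Den4}). Simon \cite[Problem 8]{Sim} conjectured that there is a.c.\ spectrum of infinite multiplicity on $[0,\infty)$ whenever
\begin{equation}\label{1.2}
\int_{\R^d}V(x)^2(1+|x|)^{1-d}\,dx<\infty
\end{equation}
This includes \eqref{1.1} with $\gamma>\frac12$. The positive results in this range of which we are aware all assume some structure of $V$. Laptev--Naboko--Safronov \cite{LNS} and Denisov \cite{Den1} treat oscillating potentials, such as divergences of decaying vector fields. Perelman \cite{Per} assumes a bound on the angular derivative. Bourgain \cite{Bou} (on $\mathbb Z^2$), Denisov \cite{Den1} and Frank--Safronov \cite{FS} take $V$ random with mean zero. Closest in spirit to the present paper are theorems valid for almost every value of a coupling constant, due to Denisov \cite{Den2} and Safronov \cite{Saf1,Saf2}. These too require $V$ to oscillate or to have some regularity.

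Recently Becker--Yang \cite{BY} disproved Simon's conjecture. For each $d\ge2$ they constructed a bounded $V$ satisfying \eqref{1.2} for which $-\Delta+V$ has pure point spectrum. Their example consists of lenses and thin barriers, and is not claimed to satisfy \eqref{1.1} with $\gamma>\frac12$.

We will show that the one-dimensional threshold $\gamma>\frac12$ is valid in every dimension, with no structural assumption on $V$, once the free background is replaced by a typical {\it adiabatic\/} one. To define these backgrounds, fix $0<\alpha<\beta<1$ and $\varphi\in C_c^\infty(-1,1)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-\frac34,\frac34]$. Let
\begin{equation}\label{1.3}
W_\omega(r)\equiv r^{-\alpha}\sum_{j\ge2}\omega_j\varphi_j(r)\qquad\qquad\varphi_j(r)\equiv\varphi(r^{1-\beta}-j)
\end{equation}
where the $\omega_j$ are independent random variables with a common density $h\in C_c^\infty(-1,1)$. Then for each $m\ge0$, uniformly in $\omega$,
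\begin{equation}\label{1.4}
|W_\omega^{(m)}(r)|\le C_m(1+r)^{-\alpha-m\beta}
\end{equation}
On its own such a term is harmless. All partial waves of $-\Delta+W_\omega(|x|)$ have WKB asymptotics at all positive energies (Lemma \ref{L2.1}), so its positive spectrum is purely a.c.\ for every $\omega$ \cite{Sto}. We prove the following.

\begin{theorem}[=Theorem \ref{T5.2}]\label{T1.1}
Let $d\ge2$, $\frac12<\gamma\le1$ and $0<\alpha<\beta<2\gamma-1$. If $V$ satisfies \eqref{1.1}, then for almost every $\omega$ the operator
\[
H_\omega\equiv-\Delta+V(x)+W_\omega(|x|)
\]
has a.c.\ spectrum of infinite multiplicity at Lebesgue almost every $E>0$.
\end{theorem}

{\it Remarks.}
1. The potential $V$ is deterministic and is not modified. All the randomness is in a smooth function of one variable, whose law does not depend on $V$. The null set of $\omega$'s does depend on $V$.
\smallskip

2. The theorem fails for $\gamma=\frac12$, whatever $\alpha$ and $\beta$ are (Theorem \ref{T6.1}).
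\smallskip

3. We do not decide what happens for $W\equiv0$. Nor do we prove a Szeg\H o condition for $H_\omega$, or exclude embedded singular spectrum.
\smallskip

In the Coulomb case the background may decay almost as fast as $V$. Since a change of the potential on a compact set does not affect the a.c.\ part, we obtain

\begin{corollary}\label{C1.2}
Let $|V(x)|\le C(1+|x|)^{-1}$ with any $C<\infty$, and let $0<\eps<1$. Then there is a smooth radial $W$, vanishing on any prescribed ball, such that
\[
\partial_r^mW=O\bigl(r^{-(m+1)(1-\eps)}\bigr)\qquad\qquad m\ge0
\]
and $-\Delta+V+W$ has a.c.\ spectrum of infinite multiplicity at almost every $E>0$.
\end{corollary}

The proof of Theorem \ref{T1.1} uses no sum rule, and it has two steps. In the first we ignore reflections and let an outgoing wave evolve in the radial variable (for such one-way equations see Denisov \cite{Den3}). This evolution is not close to the free one, and $V$ could steer the wave away from the radial direction. But $W_\omega$ randomizes the relative phases of different angular momenta. This dissipates the Hilbert--Schmidt norm of the averaged state, and the dissipation controls the steering. The weights we use here are modelled on Davies' method for heat kernel bounds \cite{Dav}.

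In the second step we send the complex conjugate of the one-way wave back in, as a true solution, and show that on average it refocuses at its source. The errors are due to reflected and nearly tangential waves, about which nothing is known at real $\omega$. We estimate them one shell at a time by moving the corresponding $\omega_j$ into the lower half-plane, a device familiar from spectral averaging. The shell then becomes absorbing, and the errors are of second order in $V$.

Section \ref{S2} contains the WKB analysis of the background. The two steps are carried out in Sections \ref{S3} and \ref{S4}, and Theorem \ref{T1.1} is deduced in Section \ref{S5}. Section \ref{S6} treats $\gamma=\frac12$.

\section{Waves on the background}\label{S2}

Let $\calH\equiv L^2(S^{d-1})$. We write $\lan f,g\ran\equiv\int\bar fg$ for its inner product and $(f,g)\equiv\int fg$ for the bilinear pairing. Multiplication by $r^{(d-1)/2}$ identifies $L^2(\R^d)$ with $L^2(\R_+;\calH)$, and the equation $H_\omega\psi=E\psi$ becomes
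\begin{equation}\label{2.1}
-\psi''+\bigl(r^{-2}\Lambda+W_\omega(r)+V(r)\bigr)\psi=E\psi
\end{equation}
Here $\Lambda\equiv-\Delta_{S^{d-1}}+\frac14(d-1)(d-3)\ge-\frac14$, and $V(r)$ is a multiplication operator on $\calH$.

We fix a compact interval $I\subset(0,\infty)$, take $E\in I$ and put $k\equiv\sqrt E$. We also fix
\[
0<2\eps<\min\{\beta-\alpha,\,2\gamma-1-\beta\}
\]
and a number $0<\delta<\eps/500$, on which one more smallness condition is imposed in Proposition \ref{P4.3}. Let $r_t\equiv t^{1/(1-\beta)}$, so that $\supp\varphi_j\subset(r_{j-1},r_{j+1})$. Whenever an index $j$ is under discussion, we write
\[
R\equiv r_j\qquad\ell\equiv R^\beta\qquad v\equiv R^{-\gamma}\qquad\theta\equiv R^\eps\qquad\tau_j\equiv(\theta v\ell)^2
\]
Then $r_{j+1}-r_j$ is comparable to $\ell$. The decay hypothesis is used through
\begin{equation}\label{2.2}
\sum_j\tau_j\le C\int_1^\infty r^{\beta-2\gamma+2\eps}\,dr<\infty
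\end{equation}

All indices $j$ will be at least as large as some $j_0$, and $o(1)$ refers to $j_0\to\infty$. Constants $C,c>0$ do not depend on $E\in I$, $\omega$, $j$, $j_0$, or on the outer cutoff $n$ introduced below. The symbol $O(R^{-\infty})$ means $O(R^{-m})$ for every $m$. Expectation with respect to $\omega_j$ alone is denoted by $\E_j$.

Let
\[
q(r,\lambda)\equiv E-W_\omega(r)-\lambda r^{-2}
\]
The first lemma is the usual WKB construction of high order. It is valid for all $0<\alpha<\beta<1$.

\begin{lemma}\label{L2.1}
For large $r$, for $-\frac14\le\lambda\le\frac35Er^2$ and for complex $|\omega_j|\le2$, there is a function $p(r,\lambda)$ with the following properties. It depends only on those $\omega_j$ for which $r\in\supp\varphi_j$. It is analytic in them and real for real $\omega$. Moreover,
\begin{gather}
p=\sqrt q+O(r^{-2\beta})\qquad\qquad p'=O(r^{-\beta})\label{2.3}\\
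\partial_{\omega_j}^m\partial_\lambda(p-\sqrt q\,)=O(r^{-2-\alpha-2\beta})\qquad\qquad m\ge1\label{2.4}\\
e\equiv p^2-q-p^{1/2}(p^{-1/2})''=O(r^{-200})\label{2.5}
\end{gather}
\end{lemma}

\begin{proof}
We allow the larger complex ranges $|\omega_j|\le cr^\alpha$ and $\lambda$ within $cr^2$ of the given interval. For small $c$ we have $\re q\ge E/3$ and $\partial_r^mq=O(r^{-m\beta})$ there. Put $S(p)\equiv p^{1/2}(p^{-1/2})''$ and
\[
p_0\equiv\sqrt q\qquad\qquad p_{i+1}\equiv\sqrt{q+S(p_i)}
\]
Each term of $S$ contains two derivatives, so induction on $i$ gives
\[
\partial_r^m(p_{i+1}-p_i)=O\bigl(r^{-(2i+2+m)\beta}\bigr)\qquad\qquad m\ge0
\]
For $p\equiv p_i$ we get $e=S(p_{i-1})-S(p_i)=O(r^{-(2i+2)\beta})$. Taking $i$ large proves \eqref{2.3} and \eqref{2.5}, and Cauchy's estimates on the larger ranges give \eqref{2.4}. Finally, $p$ is an analytic function of finitely many derivatives of $q$ at the point $r$.
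\end{proof}

From now on $p$ and $e$ also denote the operators $p(r,\Lambda)$ and $e(r,\Lambda)$. Let $P$ be a spectral projection of $\Lambda$ onto a set of $\lambda$'s as in Lemma \ref{L2.1}. For a solution $\psi$ of \eqref{2.1} we define the outgoing and incoming amplitudes
\begin{equation}\label{2.6}
\psi_\pm\equiv\mp\frac i2\,p^{-1/2}\Bigl(P\psi'+\Bigl(\frac{p'}{2p}\pm ip\Bigr)P\psi\Bigr)
\end{equation}
Then $P\psi=p^{-1/2}(\psi_++\psi_-)$, and differentiation using \eqref{2.5} gives
\begin{equation}\label{2.7}
\psi_\pm'=\pm ip\,\psi_\pm\mp\frac i2\,p^{-1/2}(PV\psi+eP\psi)
\end{equation}

The next lemma describes the dephasing caused by a single $\omega_j$.

\begin{lemma}\label{L2.2}
Let $\omega$ be real and $\lambda,\lambda'\in[-\frac14,\frac12ER^2]$. Put $b\equiv|\lambda-\lambda'|R^{-2}$ and
\[
\Phi\equiv\int_{r_{j-1}}^{r_{j+1}}\bigl(p(r,\lambda)-p(r,\lambda')\bigr)\,dr
\]
Then for every $m\ge1$
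\begin{equation}\label{2.8}
|\E_je^{i\Phi}|\le C_m(R^{\beta-\alpha}b)^{-m}\qquad\qquad1-|\E_je^{i\Phi}|^2\ge cb^2
\end{equation}
\end{lemma}

\begin{proof}
Let $b>0$ and $B\equiv R^{\beta-\alpha}b$. We have
\[
\partial_{\omega_j}\partial_\lambda\sqrt q=-\tfrac14q^{-3/2}r^{-2-\alpha}\varphi_j
\]
By \eqref{2.4}, $\partial_{\omega_j}\Phi$ has constant sign and size comparable to $B$, and the higher derivatives are $O(B)$. Repeated integration by parts against $h$ gives the first inequality. Since $b$ is bounded, it implies the second one when $B$ exceeds a large constant $C_0$.

If $B\le C_0$, let $\omega_j^*$ be an independent copy of $\omega_j$. Then
\[
1-|\E_je^{i\Phi}|^2=\E\bigl[1-\cos\bigl(\Phi(\omega_j)-\Phi(\omega_j^*)\bigr)\bigr]
\]
On the event $|\omega_j-\omega_j^*|\le c$ the argument of the cosine is at most $1$ in size. That event contributes at least $cB^2\ge cb^2$.
\end{proof}

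\section{On an argument of Davies}\label{S3}

In this section we construct the one-way waves and show that they stay nearly radial. Let $j_0$ be even, let $n>j_0+4$ be odd, and put
\[
\rin\equiv r_{j_0-1/2}\qquad\qquad\rout\equiv r_{n+1/2}
\]
In this section and the next one we replace $V$ by its restriction to
\begin{equation}\label{3.1}
r_{j_0+3}<r<r_{n-1/2}
\end{equation}

For even $j$ we call $S_j\equiv[r_{j-1},r_{j+1})$ a {\it step}. The steps tile a half-line. Among the even-indexed variables, only $\omega_j$ affects $W_\omega$ on $S_j$. By \eqref{3.1}, if $V$ does not vanish on $S_j$, then both $S_{j-2}$ and $S_j$ lie in $[\rin,\rout]$. On $S_j$ we define
\[
K\equiv R^{-2}(\Lambda+\tfrac14)\ge0\qquad P\equiv\one(K\le\tfrac12E)\qquad\til P\equiv\one(K\le\tfrac12\delta E)
\]
The projections $P,\til P$ increase from step to step, and have rank $O(R^{d-1})$.

We will need the part of $V$ which changes $K$ only slightly. Let $\chi$ be a real even smooth function, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. In a real orthonormal eigenbasis of $K$, with eigenvalues $K_a$, let
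\[
V^\flat(r)_{ab}\equiv\chi\bigl(\theta(K_a-K_b)\bigr)V(r)_{ab}\qquad\qquad r\in S_j
\]
This operator is real and symmetric. Put $M\equiv e^{\theta K}$. The Fourier transforms of $\chi(x)e^{tx}$, $|t|\le1$, are bounded in $L^1$. So $M^tV^\flat M^{-t}$ is an integral of the operators $e^{iyK}Ve^{-iyK}$ against a measure of bounded mass, and
\begin{equation}\label{3.2}
\|M^tV^\flat(r)M^{-t}\|\le Cv\qquad\qquad|t|\le1
\end{equation}

Let $Y$ be a real unit eigenvector of $\Lambda$, and let $j_0$ be so large that $\theta KY=\kappa_0Y$ with $\kappa_0\le1$ on the first step. We define $u$ and $\til u$ on $[\rin,\rout]$ by $u(\rin)=\til u(\rin)=Y$ and
\begin{align}
u'&=i(p-\calV)u&\calV&\equiv\tfrac12p^{-1/2}PVPp^{-1/2}\label{3.3}\\
\til u'&=i(p-\til\calV)\til u&\til\calV&\equiv\tfrac12p^{-1/2}\til PV^\flat\til Pp^{-1/2}\label{3.4}
\end{align}
Thus $u=Pu$ and $\til u=\til P\til u$. For real $\omega$ both evolutions preserve inner products.

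The first lemma says that $\til u$ practically never reaches the cutoff $\til P$.

\begin{lemma}\label{L3.1}
For $r\in S_j\cap[\rin,\rout]$,
\[
\E\,\|\one(K>\tfrac14\delta E)\,\til u(r)\|^2=O(R^{-\infty})
\]
\end{lemma}

\begin{proof}
We freeze the odd-indexed variables, so that the propagators of \eqref{3.4} over different steps are independent. Let $X$ be the expectation of the projection onto $\til u$ at the beginning of the step $S_j$, and let $Z\equiv MXM$. If $U$ is the propagator over this step, put
\[
\hat U\equiv MUM^{-1}\qquad\qquad F\equiv\hat UZ\hat U^*
\]
The corresponding weighted average at the end of the step is $\E_jF$. We claim that its Hilbert--Schmidt norm satisfies
\begin{equation}\label{3.5}
\|\E_jF\|_2^2\le(1+C\tau_j)\|Z\|_2^2
\end{equation}
This is clear if $V$ vanishes on the step, because $U$ then commutes with $M$.

Otherwise let $D(r)\equiv\exp\bigl(i\int_{r_{j-1}}^rp\bigr)$ and $D\equiv D(r_{j+1})$, and let
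\[
A\equiv-i\int_{S_j}D(r)^*\til\calV(r)D(r)\,dr=-A^*
\]
By \eqref{3.2} and the Dyson series,
\begin{equation}\label{3.6}
\hat U=D\bigl(1+MAM^{-1}+O(v^2\ell^2)\bigr)\qquad\qquad\|M^tAM^{-t}\|\le Cv\ell
\end{equation}
for $|t|\le1$. Hence
\[
\hat U^*\hat U=1+MAM^{-1}-M^{-1}AM+O(v^2\ell^2)=1+[K,G]+O(v^2\ell^2)
\]
where $G\equiv\theta\int_{-1}^1M^tAM^{-t}\,dt$ has norm at most $C\theta v\ell$. We have
\[
|\tr([K,G]Z^2)|=|\tr(G[Z^2,K])|\le2\|G\|\,\|Z\|_2\,\|[K,Z]\|_2
\]
So $\|F\|_2^2=\tr(\hat U^*\hat UZ\hat U^*\hat UZ)$ satisfies, for every $\omega_j$,
\begin{equation}\label{3.7}
\|F\|_2^2\le(1+Cv^2\ell^2)\|Z\|_2^2+C\theta v\ell\,\|Z\|_2\,\|[K,Z]\|_2
\end{equation}

The last term is of first order in $V$, and it will be absorbed by the variance
\[
\Var F\equiv\E_j\|F-\E_jF\|_2^2=\E_j\|F\|_2^2-\|\E_jF\|_2^2
\]
The entries of $DZD^*$ are $e^{i\Phi}Z_{ab}$, with $\Phi$ as in Lemma \ref{L2.2}. Therefore
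\[
\Var(DZD^*)\ge c\sum_{a,b}|K_a-K_b|^2|Z_{ab}|^2=c\,\|[K,Z]\|_2^2
\]
By \eqref{3.6}, $\|F-DZD^*\|_2\le Cv\ell\|Z\|_2$, and so
\begin{equation}\label{3.8}
\Var F\ge c\,\|[K,Z]\|_2^2-Cv^2\ell^2\|Z\|_2^2
\end{equation}
Subtracting \eqref{3.8} from the expectation of \eqref{3.7} and completing the square gives \eqref{3.5}.

The operator $\theta K=R^{\eps-2}(\Lambda+\frac14)$ decreases from step to step, so passing to the next weight $M$ does not increase the Hilbert--Schmidt norm. By \eqref{3.5} and \eqref{2.2}, $\|Z\|_2\le C$ on all steps. Using \eqref{3.2} inside the step, we get
\[
\E\|M\til u(r)\|^2\le C\tr Z\le C(\rank\til P)^{1/2}\|Z\|_2\le CR^d
\]
On the range of $\one(K>\frac14\delta E)$ we have $M\ge\exp(\frac14\delta ER^\eps)$, and the lemma follows.
\end{proof}

Next we show that the long jumps, which were removed from $\til u$, hardly matter.

\begin{lemma}\label{L3.2}
$\E\|u(\rout)-\til u(\rout)\|^2\le C\sum_{j\ge j_0}\tau_j$.
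\end{lemma}

\begin{proof}
Both vectors have norm one and $\lan\til u,u\ran=1$ at $\rin$. Also,
\[
\lan\til u,u\ran'=i\lan\til u,(\til\calV-\calV)u\ran
\]
It is therefore enough to bound the expectation of the right side by $Cv^2\ell$ on each step on which $V$ does not vanish. We have
\[
\til PV^\flat\til P-\til PVP=-\til PV^\flat(P-\til P)-\til P(V-V^\flat)P
\]
Since $V^\flat$ changes $K$ by at most $\theta^{-1}$, the first term sees only the part of $\til u$ with $K>\frac14\delta E$. It contributes $O(R^{-\infty})$ by Lemma \ref{L3.1}.

The second term contributes $-i\lan\til u,Tu\ran$, where
\[
T\equiv\tfrac12p^{-1/2}P(V-V^\flat)Pp^{-1/2}
\]
We have $\|T\|\le Cv$, and $T_{ab}=0$ unless $|K_a-K_b|\ge(2\theta)^{-1}$. For $r\in S_j$,
\[
u(r)=D(r)D_-u(r_{j-3})+O(v\ell)\qquad\qquad D_-\equiv\exp\Bigl(i\int_{S_{j-2}}p\Bigr)
\]
and the same holds for $\til u$. The error terms contribute $O(v^2\ell)$.

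In the main term, only $D_-$ depends on $\omega_{j-2}$. Averaging in $\omega_{j-2}$ multiplies each nonzero entry of $D(r)^*TD(r)$ by a factor $\E_{j-2}e^{i\Phi}$ with $b\ge c\theta^{-1}$. This factor is $O(R^{-\infty})$ by \eqref{2.8}, because $\eps<\beta-\alpha$. There are only polynomially many entries, so the main term is $O(R^{-\infty})$ as well.
\end{proof}

\section{Control of the reflected waves}\label{S4}

We now return to the true equation. Let $\psi$ be the solution of \eqref{2.1} in the ball $|x|<\rout$, regular at the origin, with the boundary condition
\begin{equation}\label{4.1}
\psi'(\rout)-ik\psi(\rout)=g\qquad\qquad g\equiv-2i\sqrt k\;\overline{\til u(\rout;\bar\omega)}
\end{equation}
Its incoming part is essentially the time reversal of $\til u$. We have written $\bar\omega$ in order to make $g$ analytic in $\omega$.

We will let one variable be complex, $\omega_j=x-is$ with $s\ge0$, and keep the others real. Then
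\[
W_\omega=\re W_\omega-i\eta\qquad\qquad\eta(r)\equiv sr^{-\alpha}\varphi_j(r)
\]
By Green's identity, the inward flux $\calJ\equiv-\im\lan\psi,\psi'\ran$ satisfies
\begin{equation}\label{4.2}
\calJ(r)=\int_0^r\eta\|\psi\|^2\qquad\qquad\|g\|^2=\|\psi'(\rout)+ik\psi(\rout)\|^2+4k\calJ(\rout)
\end{equation}
If $g$ is replaced by $0$, then \eqref{4.2} forces $\psi=\psi'=0$ at $\rout$. Hence $\psi\equiv0$, by unique continuation for bounded potentials. The Fredholm alternative now shows that $\psi$ exists, is unique, and is analytic in $\omega_j$ up to and including the real axis.

Define $\psi_\pm$ by \eqref{2.6} with the projection $P$ of Section \ref{S3}, and let $Q\equiv1-P$. The function $(\psi_-,u)$ is continuous at the ends of the steps, because $P$ increases and $u=Pu$. The operators $p,P,V$ are symmetric for the bilinear pairing. So when we differentiate using \eqref{2.7} and \eqref{3.3}, the terms containing $\psi_-$ cancel, and
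\begin{equation}\label{4.3}
(\psi_-,u)(\rout)-(\psi_-(\rin),Y)=\sum_{j=j_0}^nI_j
\end{equation}
where
\[
I_j\equiv\frac i2\int_{C_j}\bigl(V(p^{-1/2}\psi_++Q\psi)+eP\psi,\;p^{-1/2}u\bigr)\,dr
\]
and $C_j\equiv[r_{j-1/2},r_{j+1/2}]$. We also put $\hat C_j\equiv[r_{j-3/4},r_{j+3/4}]$. On this interval $\varphi_j=1$.

Each $I_j$ is of first order in $V$. We will see that it becomes of second order when the shell absorbs. The amount of absorption we need is $s=s_0$, where
\begin{equation}\label{4.4}
s_0\equiv2k\kappa R^\alpha\qquad\qquad\kappa\equiv\frac{50\ln R}{r_{j+1}-r_j}
\end{equation}
Notice that $s_0=O(R^{\alpha-\beta}\ln R)$. For $s=s_0$ we have $\eta/2k=(1+o(1))\kappa$ on $\hat C_j$, and for all $s\le s_0$
\begin{equation}\label{4.5}
\int\frac\eta{2k}\le101\ln R
\end{equation}

\begin{lemma}\label{L4.1}
Let $j_0\le j<n$, $|x|\le1$ and $\omega_j=x-is_0$. Put
\[
\rho(r)\equiv(1-3\delta)\int_r^\infty\frac\eta{2k}
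\]
Then
\begin{gather}
\|e^\rho\psi\|_{L^2(\hat C_j)}\le C\ell^{1/2}\|g\|\label{4.6}\\
\|e^\rho\psi_+\|_{L^2(C_j)}+\|e^\rho Q\psi\|_{L^2(C_j)}\le Cv\ell^{3/2}\|g\|\label{4.7}
\end{gather}
\end{lemma}

\begin{proof}
If $\zeta$ is a real Lipschitz function with compact support and $y$ is an $\calH$-valued function which is locally in $H^2$, then
\begin{equation}\label{4.8}
-\int\lan\zeta^2y,y''\ran=\int\Bigl(\|(\zeta y)'\|^2-\|\zeta'y\|^2+2i\im\lan\zeta'y,(\zeta y)'\ran\Bigr)
\end{equation}
We will use this identity twice.

{\it The bound \eqref{4.6}.} Let $L$ be a large constant depending on $\delta$, and let $[a,a+L]$ meet $\supp\varphi_j$. Take $0\le\zeta\le1$ supported in this interval, with $\int\zeta^2\ge(1-\delta)L$ and $|\zeta'|\le2/(\delta L)$. There we have $r^{-2}\Lambda+\re W_\omega+V\ge-o(1)$. So the real part of \eqref{4.8} with $y=\psi$ gives
\[
\int\|(\zeta\psi)'\|^2\le(1+\delta)^2k^2\int_a^{a+L}\|\psi\|^2
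\]
Since $\calJ$ is nondecreasing,
\[
(1-\delta)L\calJ(a)\le\int\zeta^2\calJ=-\im\int\lan\zeta\psi,(\zeta\psi)'\ran\le(1+\delta)k\int_a^{a+L}\|\psi\|^2
\]
Let $\eta_a\equiv\min_{[a,a+L]}\eta$, which is $o(1)$. By \eqref{4.2},
\[
\calJ(a+L)\ge\bigl(1+(1-2\delta)L\eta_a/k\bigr)\calJ(a)\ge e^{(1-3\delta)L\eta_a/k}\calJ(a)
\]
We iterate this. The Riemann sums $\sum L\eta_a$ differ from the integrals of $\eta$ by $O(1)$, and $4k\calJ(\rout)\le\|g\|^2$. Hence $\calJ\le C\|g\|^2e^{-2\rho}$. Integration by parts and \eqref{4.5} now give
\[
\int\eta e^{2\rho}\|\psi\|^2=\int e^{2\rho}\calJ'=\calJ(\rout)+2\int|\rho'|e^{2\rho}\calJ\le C\|g\|^2\ln R
\]
As $\eta\ge c\ell^{-1}\ln R$ on $\hat C_j$, \eqref{4.6} follows.

{\it The bound for $\psi_+$.} The projection $P$ takes at most two values on $C_j$. We fix one of them and use it on all of $\hat C_j$. By \eqref{2.1}, $\|P\psi''\|\le C\|\psi\|$ there. Hence
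\begin{equation}\label{4.9}
\|\psi_+(a)\|\le C\|\psi\|_{L^2(a,a+1)}
\end{equation}
By \eqref{2.3}, $\im p\ge-CR^{-2\beta}$. So the propagator of $y'=ipy$ is bounded on $\hat C_j$ in the outward direction.

Let $a\equiv r_{j-3/4}$ and $r\in C_j$. By \eqref{4.4}, $e^{\rho(r)-\rho(a)}\le R^{-1}\le v$. Since $\rho$ is nonincreasing, Duhamel's formula for \eqref{2.7} together with \eqref{4.9} and \eqref{4.6} gives
\[
e^{\rho(r)}\|\psi_+(r)\|\le Cv\ell^{1/2}\|g\|+Cv\int_a^re^\rho\|\psi\|\le Cv\ell\|g\|
\]
This proves the first half of \eqref{4.7}.

{\it The bound for $Q\psi$.} The function $y\equiv Q\psi$ solves
\begin{equation}\label{4.10}
-y''+(r^{-2}\Lambda+\re W_\omega-E-i\eta)y=-QV\psi
\end{equation}
On the range of $Q$ we have $r^{-2}\Lambda+\re W_\omega-E\ge-(0.8k)^2$ throughout $\hat C_j$. These waves are radially slower than the others, so they are absorbed faster.

Let $w$ be the continuous function which equals $e^\rho$ on $C_j$, is constant to the left of $C_j$, and decays like $e^{-1.1\kappa r}$ to the right of it. Then $|w'|\le1.1\kappa w$ and $w\le e^\rho$ on $\hat C_j$. Each component of $\hat C_j\setminus C_j$ has length $(12.5+o(1))\kappa^{-1}\ln R$. So $w\le ve^\rho$ within distance $1$ of either end of $\hat C_j$. Let $\zeta$ be $w$ times a cutoff which is supported in $\hat C_j$, is linear on these two unit intervals, and equals $1$ between them. Put
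\[
z\equiv\zeta y\qquad\qquad B\equiv v\ell^{1/2}\|g\|
\]
With all norms taken in $L^2(\hat C_j)$, \eqref{4.6} gives
\[
\|\zeta QV\psi\|\le CB\qquad\qquad\|\zeta'y\|\le1.1\kappa\|z\|+CB
\]
We pair \eqref{4.10} with $\zeta^2y$ and use \eqref{4.8}. The real and imaginary parts yield
\begin{align*}
\|z'\|^2&\le(0.8k)^2\|z\|^2+\|\zeta'y\|^2+CB\|z\|\\
0.99\cdot2k\kappa\|z\|^2&\le2\|\zeta'y\|\,\|z'\|+CB\|z\|
\end{align*}
Suppose that $\kappa\|z\|>C_1B$ with $C_1$ large. Then $\|\zeta'y\|\le1.11\kappa\|z\|$. Since $\kappa=o(1)$, the first inequality gives $\|z'\|\le0.81k\|z\|$. The right side of the second inequality is then at most $0.91\cdot2k\kappa\|z\|^2$, a contradiction. So $\|z\|\le C_1B/\kappa\le Cv\ell^{3/2}\|g\|$, which completes the proof.
\end{proof}

\begin{lemma}\label{L4.2}
For $j_0\le j\le n$ we have $|\E_jI_j|\le C\tau_j$, uniformly in the other variables.
\end{lemma}

\begin{proof}
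Let $\omega_j=x-is$ with $|x|\le1$ and $0<s\le s_0$. Off $\supp\varphi_j$ the operator $p$ is self-adjoint. On $\supp\varphi_j$ we have $\im\sqrt q=\eta/(2\re\sqrt q\,)$, and so \eqref{2.3} gives
\begin{align*}
\im p&\ge(1-\delta)\frac\eta{2k}-CR^{-2\beta}&&\text{on the range of }P\\
\im p&\le(1+\delta)\frac\eta{2k}+CR^{-2\beta}&&\text{on the range of }\til P
\end{align*}
The function $\overline{\til u(r;\bar\omega)}$ solves $y'=-i(p-\til\calV)y$ and lies in the range of $\til P$. Since $v\ell$ and $R^{-2\beta}\ell$ are $o(1)$, Gronwall's inequality gives
\begin{equation}\label{4.11}
\begin{split}
\|u(r)\|&\le C\exp\Bigl(-(1-\delta)\int_{\rin}^r\frac\eta{2k}\Bigr)\\
\|g\|&\le C\exp\Bigl((1+\delta)\int_{\rin}^{\rout}\frac\eta{2k}\Bigr)
\end{split}
\end{equation}

We first derive a crude bound. By \eqref{4.11} and \eqref{4.5}, $\|u\|\le C$ and $\|g\|\le CR^{103}$. By \eqref{4.2}, the $L^2$ norm of $\psi$ on the part of $\hat C_j$ inside the ball is at most $C(sR^{-\alpha})^{-1/2}\|g\|$. With \eqref{4.9} this gives
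\begin{equation}\label{4.12}
|I_j(x-is)|\le CR^{104}s^{-1/2}
\end{equation}
By \eqref{2.5}, the term of $I_j$ containing $e$ obeys the same bound with an extra factor $R^{-200}$. In particular, that term is $O(\tau_j)$ at $s=s_0$.

Now let $s=s_0$ and consider the terms containing $V$. By \eqref{3.1} they vanish unless $j_0+3\le j<n$, and in that case $\supp\varphi_j\subset[\rin,\rout]$. The growth of $g$ is then almost exactly compensated by the decay of $u$ and $\psi$. Indeed, \eqref{4.11}, \eqref{4.5} and $\delta<\eps/500$ give
\[
\|g\|\,\|u(r)\|\,e^{-\rho(r)}\le C\exp\Bigl(4\delta\int\frac\eta{2k}\Bigr)\le C\theta
\]
By \eqref{4.7} and the Cauchy--Schwarz inequality, these terms are at most $Cv\cdot\ell^{1/2}\cdot v\ell^{3/2}\cdot\theta$. Altogether,
\begin{equation}\label{4.13}
|I_j(x-is_0)|\le C\tau_j
\end{equation}

It remains to move the contour. For $m\ge1$, take the almost analytic extension
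\[
\til h(x,s)\equiv\sum_{l=0}^mh^{(l)}(x)\frac{(-is)^l}{l!}
\]
Since $I_j$ is analytic in $\omega_j$, integration by parts in $x$ gives
\[
\frac d{ds}\int\til h(x,s)I_j(x-is)\,dx=\frac{i(-is)^m}{m!}\int h^{(m+1)}(x)I_j(x-is)\,dx
\]
We integrate this over $0<s<s_0$. By \eqref{4.13} and \eqref{4.12},
\[
|\E_jI_j|\le C_m\tau_j+C_mR^{104}s_0^m
\]
As $s_0=O(R^{\alpha-\beta}\ln R)$, the last term is $O(\tau_j)$ when $m$ is large.
\end{proof}

We can now show that the time reversed wave refocuses.

\begin{proposition}\label{P4.3}
If $\delta$ is small and $j_0$ is large, then for all $E\in I$ and all odd $n>j_0+4$
\[
\re\E\,(\psi_-(\rin),Y)\ge\tfrac12
\]
\end{proposition}

\begin{proof}
By \eqref{4.3}, Lemma \ref{L4.2} and \eqref{2.2}, the expectation equals $\E(\psi_-,u)(\rout)+o(1)$. Let $\omega$ be real. Then $\calJ=0$, so \eqref{4.1} and \eqref{4.2} give $\|\psi(\rout)\|\le\|g\|/k=2/\sqrt k$. By \eqref{2.6} and \eqref{4.1}, at $\rout$ we have
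\[
\psi_-=(k/p)^{1/2}\,\overline{\til u}+\frac i2\,p^{-1/2}\Bigl(i(k-p)+\frac{p'}{2p}\Bigr)P\psi
\]
On the range of $\til P$ we have $|p-k|\le k\delta+o(1)$. It follows that at $\rout$
\[
|(\psi_-,u)-\lan\til u,u\ran|\le C'\|(p-k)u\|+o(1)\le C''\bigl(\delta+\|u-\til u\|\bigr)+o(1)
\]
where $C',C''$ depend only on $I$. Fix $\delta$ with $C''\delta\le\frac14$. Since $|\lan\til u,u\ran-1|\le\|u-\til u\|$, Lemma \ref{L3.2} finishes the proof.
\end{proof}

\section{The main result}\label{S5}

We now convert Proposition \ref{P4.3} into a lower bound for a matrix spectral density. Fix $N\ge1$ and real orthonormal eigenvectors $Y_1,\dots,Y_N$ of $\Lambda$. Take $j_0$ so large that the previous sections apply to each of them. Let $\til H_\omega$ be $H_\omega$ with $V$ replaced by zero for $|x|\le r_{j_0+3}$.

Let $0<\xi\le1$ be small, depending only on $I$. Let $f_1,f_2$ be the indicator functions of $[\rin-2\xi,\rin-\xi]$ and $[\rin-\xi,\rin]$. Define $B:\C^{2N}\to L^2(\R_+;\calH)$ by sending the standard basis to the functions $f_mY_l$, where $m=1,2$ and $l=1,\dots,N$. Let
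\[
\nu_\omega(\,\cdot\,)\equiv B^*\,\one(\til H_\omega\in\cdot\,)\,B
\]
This is a matrix measure with $\tr\nu_\omega(\R)\le2N$. We denote the density of its a.c.\ part by $\nu_\omega'$.

\begin{lemma}\label{L5.1}
There is $c>0$, independent of $N$, such that for almost every $E\in I$
\[
\E\tr\sqrt{\nu_\omega'(E)}\ge cN
\]
\end{lemma}

\begin{proof}
Let $H_n$ be the self-adjoint operator, defined by its quadratic form, which acts as in \eqref{2.1} and \eqref{3.1} for $r<\rout$ and as $-d^2/dr^2$ for $r>\rout$. Let $\nu_n$ be the corresponding matrix measure. On any given function in $C_c^\infty(\R^d)$, $H_n$ agrees with $\til H_\omega$ for large $n$. These functions form a core for $\til H_\omega$. So $H_n\to\til H_\omega$ in the strong resolvent sense, and $\nu_n\to\nu_\omega$ weakly.

Let $a\in\C^{2N}$. In the ball $|x|<\rout$, the function $y\equiv(H_n-z)^{-1}Ba$ solves the problem with boundary condition $y'=i\sqrt z\,y$. As in Section \ref{S4}, this problem is uniquely solvable also for $z=E\in I$, with continuous dependence on $z$. For $z=E$ put $\Gamma a\equiv y(\rout)$. Green's identity, in its sesquilinear and bilinear forms, gives
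\begin{equation}\label{5.1}
\nu_n'(E)=\frac k\pi\,\Gamma^*\Gamma\qquad\qquad\int(\psi,Ba)\,dr=(g,\Gamma a)
\end{equation}

Let $\til u_l$ and $\psi^l$ correspond to $Y=Y_l$. On $[\rin-2\xi,\rin]$ we have $V=0$, so the scalar function $(\psi^l,Y_l)$ solves $y''=-(E+o(1))y$ there. As $\xi$ is small, its Cauchy data at $\rin$ are linear combinations of its integrals against $f_1$ and $f_2$. The coefficients are bounded in terms of $I$ only. Hence by \eqref{2.6}, \eqref{5.1} and \eqref{4.1},
\[
(\psi^l_-(\rin),Y_l)=\lan\til u_l(\rout),\Gamma a_l\ran
\]
where $a_l$ is supported in the two coordinates belonging to $Y_l$, and $|a_l|\le C$.

The vectors $\til u_l(\rout)$ are orthonormal and the $a_l$ are orthogonal. So the sum of these numbers over $l$ is at most $C\tr\sqrt{\Gamma^*\Gamma}$ in absolute value. Proposition \ref{P4.3} now gives
\[
\E\tr\sqrt{\nu_n'(E)}\ge cN\qquad\qquad E\in I
\]

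The function $A\mapsto\tr\sqrt A$ is concave and monotone on positive matrices. Therefore, for each closed interval $I'\subset I$,
\[
\E\tr\sqrt{\nu_n(I')/|I'|}\ge cN
\]
The same inequality holds for $\nu_\omega$. To see this, majorize $\one_{I'}$ by a continuous function, let $n\to\infty$, and then let the majorant decrease to $\one_{I'}$.

Finally, take $I'=[E-t,E+t]$ and let $t\downarrow0$. For almost every $E$, the matrices $\nu_\omega(I')/|I'|$ converge almost surely to $\nu_\omega'(E)$. Since $\E\tr\nu_\omega$ is a finite measure, their expected traces stay bounded for almost every $E$. The random variables $\tr\sqrt{\nu_\omega(I')/|I'|}$ are then bounded in $L^2$, and we may pass to the limit under the expectation.
\end{proof}

\begin{theorem}\label{T5.2}
Let $d\ge2$, $\frac12<\gamma\le1$ and $0<\alpha<\beta<2\gamma-1$, and let $V$ satisfy \eqref{1.1}. Then almost surely the multiplicity $m_\omega(E)$ of the a.c.\ part of $H_\omega$ is infinite for almost every $E>0$.
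\end{theorem}

\begin{proof}
By Birman's theorem \cite[Theorem XI.10]{RS}, two Schr\"odinger operators with bounded potentials which agree outside a compact set have unitarily equivalent a.c.\ parts. So, up to null sets of energies, $m_\omega$ is also the multiplicity function of $\til H_\omega$, and it is unchanged when finitely many $\omega_j$ are changed.

The function $m_\omega(E)$ is jointly measurable, being a supremum of ranks of countably many matrix densities. Fix $m<\infty$. Apply Kolmogorov's zero--one law to the Lebesgue measure of $\{m_\omega\le m\}$ in each rational interval. It shows that $\{E\in I:m_\omega(E)\le m\}$ almost surely agrees, up to a null set, with a nonrandom set $S$. Notice that $S$ does not depend on $N$.

For almost every $E\in S$ we have $\rank\nu_\omega'(E)\le m$, and so
\[
\tr\sqrt{\nu_\omega'(E)}\le\sqrt{m\tr\nu_\omega'(E)}
\]
By Lemma \ref{L5.1} and the Cauchy--Schwarz inequality,
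\[
cN|S|\le\E\int_S\sqrt{m\tr\nu_\omega'(E)}\,dE\le\sqrt{2mN|S|}
\]
Letting $N\to\infty$ gives $|S|=0$. Since $m$ and $I$ were arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1.2}]
Apply Theorem \ref{T5.2} with $\gamma=1$ and $1-\eps<\alpha<\beta<1$. Pick an $\omega$ for which its conclusion holds, and replace finitely many $\omega_j$ by zero. The bounds on $W$ follow from \eqref{1.4}.
\end{proof}

\section{The critical rate of decay}\label{S6}

We conclude by showing that no choice of $\alpha$ and $\beta$ allows $\gamma=\frac12$. The proof is the Pr\"ufer argument of Kiselev--Last--Simon \cite{KLS}, with WKB waves in place of plane waves.

\begin{theorem}\label{T6.1}
Let $d\ge2$ and $0<\alpha<\beta<1$. There is a radial $V$ satisfying \eqref{1.1} with $\gamma=\frac12$ such that $H_\omega$ almost surely has no a.c.\ spectrum.
\end{theorem}

\begin{proof}
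Let $V(r)\equiv\sigma_nn^{-1/2}$ on $[n,n+1)$ for $n\ge1$, and $V\equiv0$ on $[0,1)$. Here the $\sigma_n=\pm1$ are independent fair signs. Fix $\omega$, an eigenvalue $\lambda$ of $\Lambda$, and $k>0$ with $k\notin\pi\mathbb Q$.

Let $\psi$ be the real solution of the corresponding scalar equation \eqref{2.1} with some fixed nonzero Cauchy data at $r=1$. Then $\psi_-=\overline{\psi_+}$, and we write $\psi_+(n)=\varrho_ne^{i\vartheta_n}$ for large $n$. By \eqref{2.7} and constancy of the Wronskian,
\[
\psi_+(n+1)=A_n\psi_+(n)+B_n\overline{\psi_+(n)}\qquad\qquad|A_n|^2-|B_n|^2=1
\]
Since $p\to k$, the Dyson series gives $A_n\to e^{ik}$ and
\[
B_n/A_n=\sigma_nn^{-1/2}b_n+n^{-1}b_n'+O(n^{-3/2})
\]
where $b_n,b_n'$ are convergent sequences not depending on the signs, and
\[
b\equiv\lim|b_n|=\frac{|\sin k|}{2k^2}>0
\]
Hence
\[
\ln\frac{\varrho_{n+1}}{\varrho_n}=\frac{\sigma_n}{\sqrt n}\re\bigl(b_ne^{-2i\vartheta_n}\bigr)+\frac1n\Bigl(\frac{b^2}2+T(\vartheta_n)+o(1)\Bigr)
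\]
with a fixed trigonometric polynomial $T$ of mean zero.

The first terms are martingale differences with variances $O(1/n)$. Their sum up to $n$ is almost surely $o(\ln n)$. Since $\vartheta_{n+1}-\vartheta_n\to k$ modulo $2\pi$, the Ces\`aro means of $T(\vartheta_n)$ tend to zero. Thus, almost surely,
\[
\frac{\ln\varrho_n}{\ln n}\to\frac{b^2}2
\]
In particular, the norm of the transfer matrix from $1$ to $r$ tends to infinity.

By Last--Simon \cite{LS}, at almost every energy in the essential support of the a.c.\ spectrum of a half-line operator with bounded potential, the Ces\`aro means of the squared norms of the transfer matrices have finite $\liminf$. By Fubini's theorem, for almost every choice of the signs and almost every $\omega$, no partial wave has a.c.\ spectrum in $(0,\infty)$. The negative spectrum is discrete, and the theorem follows.
\end{proof}

\end{document}
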